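\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\renewcommand{\L}{\Lambda}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Exotic Planes]{Exotic Geodesic Planes and Circle Packings}
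\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider geodesic planes in geometrically finite hyperbolic $3$-manifolds whose limit sets are circle packings. We show that the closed-or-dense dichotomy, known when the disks of the packing have disjoint closures, is false once tangencies are allowed. The manifold attached to the hexagonal prism contains a plane which is neither closed nor dense in the interior of the convex core, and such examples occur in infinitely many commensurability classes. We then prove, with no recurrence assumption, that elementary planes are the only obstruction: a plane which meets the interior of the core is closed, is dense, or accumulates on an elementary plane. For integral packings, we show that a counterexample must have infinitely many non-closed planes in its closure.
\end{abstract}

\maketitle

\section{Introduction}

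\subsection{Formulation of Results}

Let $M=\G\backslash\H^3$ be a geometrically finite hyperbolic manifold, and let $M^*$ be the interior of its convex core. A geodesic plane in $M$ is the image of a totally geodesic immersion $\H^2\to M$. If $M$ has finite volume, every plane is closed or dense, by the theorems of Ratner~\cite{Ratner} and Shah~\cite{Shah}. McMullen, Mohammadi and Oh~\cite{MMO1,MMO2} proved that if $M$ is convex cocompact and acylindrical, then every plane meets $M^*$ in a closed or a dense subset of $M^*$. Benoist and Oh~\cite{BO} extended this to geometrically finite manifolds whose compact core is acylindrical. Their theorem covers all limit sets which are packings by round disks with disjoint closures.

Khalil~\cite{Khalil} began the study of general circle packings, in which the disks may be tangent. He showed that the thick recurrence of horocycles used in~\cite{MMO1} fails generically because of the rank-$1$ cusps, gave two sufficient conditions for density, and pointed to elementary planes as a source of difficulty. Zhang~\cite{Zhang} classified the elementary planes of the Apollonian orbifold, and found a sequence of closed planes which accumulates only on finitely many of them. Whether each individual plane is closed or dense in this class of manifolds has remained open; see~\cite{Zhang,Oh} and the introduction of~\cite{Miller}.

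We answer this question in the negative, Theorem~\ref{thm: example}. We then prove a replacement for the dichotomy which holds for every circle packing, Theorem~\ref{thm: trichotomy}. Finally, we show that orbit closures like the one in our example cannot occur for integral packings, Theorem~\ref{thm: integral}.

\subsection{Preliminary Notions}

Let $G=\mathrm{PSL}_2(\C)$. By a \textbf{packing group} we mean a torsion-free geometrically finite group $\G<G$ whose domain of discontinuity $\Omega$ has infinitely many components, all of them round disks. We call these the \textbf{disks of the packing}, and write $\L$ for the limit set. The convex core of $M$ then has totally geodesic boundary, and $M$ is acylindrical in the sense of Thurston, that is, relative to its cusps~\cite[\S 2.1]{Zhang}.

Let $\mc C$ be the space of circles in $\partial\H^3$, and let $\mc C_\L$ be the closed subset of circles which meet $\L$. A circle $C$ bounds a plane $\hull(C)\subset\H^3$, and planes in $M$ correspond in this way to $\G$-orbits in $\mc C$. We write $\G^C$ for the stabilizer of $C$. The circle $C$ is \textbf{separating} if both of its complementary disks meet $\L$, or equivalently if its plane meets $M^*$. The set of separating circles is denoted by $\mc C^*$. An \textbf{accumulation point} of a set of circles is a limit of distinct members of that set.

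We call $C\in\mc C^*$ \textbf{elementary} if $C\cap\L$ has at most two non-isolated points. Such a circle has a closed orbit, and its plane meets the convex core in an ideal polygon, a punctured ideal polygon, a crown or a double crown; see~\cite[Theorem 1.5]{Khalil} and~\cite[\S 2.2]{Zhang}.

\subsection{Failure of the Dichotomy}

Put $s=1/\sqrt3$ and $\omega=e^{i\pi/3}$, and consider the open disks
\[
 O_-=\{|z|<s\},\qquad O_+=\{|z|>\sqrt3\}\cup\{\infty\},\qquad E=\{|z-(1+is)|<s\}.
\]
The inversions in the boundaries of the eight disks $O_\pm$ and $\omega^kE$ generate a discrete group. Let $\G_0$ be its orientation-preserving subgroup. The limit set of $\G_0$ is the polyhedral packing~\cite{KN} of the hexagonal prism; the same construction for the tetrahedron gives the Apollonian packing. See Figure~\ref{fig: prism}.

\begin{theorem}\label{thm: example}
Let $\G=\G_0$, and consider the circles
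\[
 C=\{\im z=1/\sqrt3\}\cup\{\infty\},\qquad C_0=\R\cup\{\infty\}.
\]
Then $\G$ is a packing group, $C$ is separating, $C_0$ is elementary, $C_0\notin\G C$, and
\[
 \overline{\G C}=\G C\cup\G C_0 .
\]
The corresponding planes $P,P_0\subset M$ satisfy $\overline P=P\cup P_0$, and $P\cap M^*$ is neither closed nor dense in $M^*$.

Moreover, the same conclusions hold for packing groups $\G$ in infinitely many commensurability classes.
\end{theorem}

\begin{figure}[htp]
\centering
\begin{tikzpicture}[scale=1.4]
\clip (-4.4,-2.85) rectangle (4.4,2.85);
\foreach \t in {0,60,...,300}{
 \filldraw[fill=gray!15] (\t:2) circle (1);
 \filldraw[fill=gray!15] (\t:0.6667) circle (0.3333);}
\filldraw[fill=gray!15] (6,0) circle (3);
\filldraw[fill=gray!15] (-6,0) circle (3);
\foreach \t in {30,90,...,330}{\draw[dashed] (\t:1.1547) circle (0.57735);}
\draw[dashed] (0,0) circle (0.57735);
\draw[dashed] (0,0) circle (1.73205);
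\draw[dashed] (3,0.57735) circle (0.57735);
\draw[dashed] (-3,0.57735) circle (0.57735);
\draw[very thick,red] (-4.4,0.57735)--(4.4,0.57735);
\draw[thick,blue] (-4.4,0)--(4.4,0);
\node[red] at (4.05,0.8) {$C$};
\node[blue] at (4.05,-0.25) {$C_0$};
\node at (2.3,-0.45) {$\Delta$};
\end{tikzpicture}
\caption{Some disks of the packing (shaded) and some mirrors (dashed). The line $C$ is orthogonal to a mirror through each of the points $\pm1,\pm3,\pm9,\dots$}
\label{fig: prism}
\end{figure}

The plane $P_0$ is a double crown, and $P$ spirals onto it. Each time $P$ passes near a spike of the crown, it makes an excursion into a rank-$1$ cusp, and these excursions become deeper and deeper. For a typical plane asymptotic to $P_0$, one has no control over the way it comes back. Here the tangency points on $C_0$ form a geometric progression with the \emph{integer} ratio $3$. This forces $P$ to be orthogonal to a mirror in every excursion, so that it comes back as its own reflection.

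Planes which are neither closed nor dense were known in quasifuchsian manifolds~\cite{MMO1}, which are cylindrical. Zhang~\cite{ZhangExotic} found one in a convex cocompact acylindrical manifold with bent convex core boundary, but that plane is closed in $M^*$. Theorem~\ref{thm: example} is consistent with~\cite{BO}, since the compact cores of our manifolds are handlebodies. It also shows that thick recurrence does not rescue the dichotomy; see Remark~\ref{rem: thick}.

\subsection{A General Trichotomy}

The next result says that the dichotomy can only fail through accumulation on an elementary plane.

\begin{theorem}\label{thm: trichotomy}
Let $\G$ be a packing group and let $\mc S\subset\mc C^*$ be $\G$-invariant. Then at least one of the following holds.
\begin{enumerate}
\item $\mc S$ is a finite union of closed orbits.
\item $\mc S$ is dense in $\mc C_\L$.
\item Some elementary circle is an accumulation point of $\mc S$.
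\end{enumerate}
In particular, a plane which meets $M^*$ is closed, is dense in $M$, or accumulates on an elementary plane. If $M$ has no elementary planes, then every plane which meets $M^*$ is closed or dense.
\end{theorem}

By Theorem~\ref{thm: example}, the third alternative cannot be omitted even when $\mc S$ is a single orbit. The proof combines results of~\cite{BO} with a new statement about blow-ups of compact subsets of the line, Proposition~\ref{prop: blowup}, which takes over where thick recurrence fails.

\subsection{Integral Packings}

Identify $G$ with $\mathrm{SO}^\circ(3,1)$. We say $\G$ is \textbf{integral} if it preserves a lattice in $\R^{3,1}$ on which the bilinear form takes integer values. Torsion-free subgroups of finite index in the Apollonian group are examples.

\begin{theorem}\label{thm: integral}
Let $\G$ be an integral packing group and let $C\in\mc C^*$. If $\overline{\G C}$ contains only finitely many non-closed orbits, then $\G C$ is closed.
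\end{theorem}

For the Apollonian group, Zhang~\cite[Conjecture 1.12]{Zhang} conjectured that a non-dense invariant subset of $\mc C^*$ differs from its closure only by elementary circles. By Theorem~\ref{thm: integral}, that conjecture implies the closed-or-dense dichotomy for the Apollonian group. We do not prove the conjecture, and the dichotomy for that particular group remains open.

Section~\ref{section: prelims} collects background material. Theorem~\ref{thm: example} is proved in Section~\ref{section: example}, by a direct argument which uses no unipotent dynamics. Section~\ref{section: blowups} treats compact subsets of the line. Theorems~\ref{thm: trichotomy} and~\ref{thm: integral} are proved in Sections~\ref{section: trichotomy} and~\ref{section: integral}.

\section{Background and Preliminaries}\label{section: prelims}

\subsection{Packing Groups}

We use the upper half space $\H^3=\{(z,t):z\in\C,\ t>0\}$ and write $\Rh=\R\cup\{\infty\}$. Angles between circles are taken in $[0,\pi/2]$. The following facts about a packing group $\G$ are standard; see~\cite{Ahlfors,Bowditch}.

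\begin{enumerate}
\item[(P1)] The disks of the packing fall into finitely many $\G$-orbits, and only finitely many have spherical diameter greater than a given $\varepsilon>0$. The stabilizer $\G^B$ of such a disk $B$ acts on $\hull(\partial B)$ with a quotient of finite area. The convex hull $\hull(\L)$ is the complement in $\H^3$ of the open half-spaces over the disks.
\item[(P2)] The convex core is the union of a compact set and finitely many disjoint cusp neighborhoods. No complete geodesic lies in a horoball, so there is a compact subset of $\H^3$ whose $\G$-translates meet every geodesic with both endpoints in $\L$. The analogous statement holds for $\G^B$ acting on $\hull(\partial B)$.
\item[(P3)] The rank-$1$ parabolic fixed points are exactly the points of tangency of the packing. If such a point is placed at $\infty$, the two disks become parallel half-planes, and its stabilizer acts by translations along the strip between them.
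\end{enumerate}
We also use that the circles whose planes meet a given compact subset of $\H^3$ form a compact subset of $\mc C$.

\begin{lemma}\label{lem: separating}
A separating circle $C$ crosses transversally the boundary of every disk of the packing which it meets. The set $C\cap\L$ has at least three points, and its isolated points are parabolic. There is a compact subset of $\mc C$ which meets every orbit in $\mc C^*$.
\end{lemma}

\begin{proof}
A circle contained in the closure of a disk $B$ of the packing has one side contained in $B$, so it is not separating. This gives the first claim. Hence the two arcs of $C\setminus\L$ adjacent to an isolated point of $C\cap \L$ lie in distinct disks, and (P3) applies. Distinct disks share at most one boundary point, so $|C\cap\L|\geq3$. The last claim now follows from (P2).
\end{proof}

\subsection{Known Rigidity Results}

A compact set $K$ with at least two points is \textbf{uniformly perfect} if there are $\varepsilon,r_0>0$ such that, for all $x\in K$ and $0<r<r_0$, some $y\in K$ satisfies $\varepsilon r\leq d(x,y)\leq r$. The following results are used only in Sections~\ref{section: trichotomy} and~\ref{section: integral}. Numbers refer to the arXiv versions.

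\begin{theorem}[Benoist--Oh~\cite{BO}, building on~\cite{MMO1,MMO2}]\label{thm: BO}
Let $\G$ be a packing group.
\begin{enumerate}
\item[(a)] \emph{(Corollary 3.4.)} Let $B$ be any round open disk which meets $\L$ and whose stabilizer $\G^B$ is finitely generated and non-elementary. Suppose that $C_n\to\partial B$, and that each $C_n$ meets the convex hull of the limit set of $\G^B$, taken in the hyperbolic metric of $B$. Then the closure of $\bigcup_n\G C_n$ contains $\mc C_\L$.
\item[(b)] \emph{(Proposition 4.2.)} If $C\in\mc C^*$ is preserved by a parabolic element of $\G$, then $\G C$ is discrete or dense in $\mc C_\L$.
\item[(c)] \emph{(Theorem 1.8 and \S 8.)} If $C\in\mc C^*$ and $C\cap\L$ contains a uniformly perfect Cantor set, then either $\G C$ is dense in $\mc C_\L$, or $\G C$ is discrete and $\G^C$ is non-elementary.
\end{enumerate}
\end{theorem}

Here \emph{discrete} means discrete in the induced topology, and such an orbit need not be closed.\footnote{Circles are oriented in~\cite{BO}. This does not affect discreteness: if the orbit of an oriented circle accumulates on the reversed circle, then by symmetry it also accumulates on itself.}

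\begin{theorem}[Khalil~{\cite[Theorem 1.4]{Khalil}}]\label{thm: Khalil}
Let $\G$ be a packing group and let $C\in\mc C^*$ have a closed orbit. Then $\G^C$ is finitely generated, and its limit set is the set of non-isolated points of $C\cap\L$. In particular, either $C$ is elementary or $\G^C$ is non-elementary.
\end{theorem}

\section{A Plane Which Is Neither Closed Nor Dense}\label{section: example}

In this section we prove Theorem~\ref{thm: example}. We first describe the groups, then compute the orbit closure, and finally vary the commensurability class.

\subsection{Reflection Groups}

\begin{definition}
Let $\mc F$ be a finite family of pairwise disjoint round open disks. An \textbf{interstice} is a component of the complement of the union of their closures. We call $\mc F$ \textbf{admissible} if there are at least three interstices, and each of them is an ideal polygon for the hyperbolic metric of some round disk, called its \textbf{circumscribed disk}.
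\end{definition}

Let $W(\mc F)$ be the group generated by the inversions in the boundaries of the members of $\mc F$, and let $\G(\mc F)$ be its orientation-preserving subgroup. Such groups are studied in~\cite{KN,LLM}. A \textbf{mirror} is a circle whose inversion belongs to $W(\mc F)$, or the plane which it bounds.

\begin{lemma}\label{lem: admissible}
If $\mc F$ is admissible, then $\G(\mc F)$ is a packing group. The disks of its packing are the $W(\mc F)$-translates of the circumscribed disks.
\end{lemma}

\begin{proof}
By Poincar\'e's theorem, $W(\mc F)$ is discrete and is the free product of the groups of order two generated by the given inversions. The complement of the half-spaces over the members of $\mc F$ is a finite-sided fundamental polyhedron. So $\G(\mc F)$ is torsion-free and geometrically finite, and $\Omega$ is the union of the translates of the closed interstices with their vertices removed. The reflections in the sides of an interstice tile its circumscribed disk $B$. Hence $B\subset\Omega$ and $\partial B\subset\L$, so $B$ is a component of $\Omega$. There are at least three components, and therefore infinitely many.
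\end{proof}

Let $\mc F_0=\{O_-,O_+,E,\omega E,\dots,\omega^5E\}$. The disk $E$ has center $2se^{i\pi/6}$ and radius $s$. So the disks $\omega^kE$ form a ring, with tangencies at the sixth roots of unity, and each is tangent to $O_-$ and $O_+$. Write $E'=\omega^{-1}E$ for the complex conjugate of $E$. The interstices are twelve triangles. The two which are adjacent to both $E$ and $E'$ have vertices $\{1,\sqrt3e^{\pm i\pi/6}\}$ and $\{1,se^{\pm i\pi/6}\}$. Their circumscribed disks are
\[
 \Delta=\{|z-2|<1\}\qquad\text{and}\qquad \Delta/3 .
\]
Thus $\mc F_0$ is admissible, with circumscribed disks $\omega^k\Delta$ and $\omega^k\Delta/3$, and $\G_0=\G(\mc F_0)$.

\subsection{The Orbit Closure}\label{subsection: closure}

In this subsection $\mc F$ is any admissible family with the following property, which $\mc F_0$ has.
\begin{enumerate}
\item[$(\ast)$] The disks $O_\pm$, $\pm E$ and $\pm E'$ belong to $\mc F$, and the twelve disks $\omega^k\Delta$ and $\omega^k\Delta/3$ are among its circumscribed disks.
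\end{enumerate}
Write $W=W(\mc F)$ and $\G=\G(\mc F)$, and let $C$ and $C_0$ be as in Theorem~\ref{thm: example}.

The inversions in $\partial O_+$ and $\partial O_-$ are $z\mapsto3/\bar z$ and $z\mapsto1/(3\bar z)$. Their product is $\delta(z)=9z$. Hence $\pm3^j\Delta$ is a disk of the packing for every $j\in\Z$. Since $\Delta\cap\R=(1,3)$, we get
\begin{equation}\label{eq: crown}
 C_0\cap\L=\{0,\infty\}\cup\{\pm3^j:j\in\Z\}.
\end{equation}
Both $C$ and $C_0$ cross $\partial\Delta\subset\L$, so they are separating, and $C_0$ is elementary.

For $j\geq0$, let $E_j^\pm$ be the open disk with center $\pm3^j+is$ and radius $s$. These disks have disjoint closures, and their boundaries are orthogonal to $C$. The next lemma is the key observation.

\begin{lemma}\label{lem: mirrors}
Each circle $\partial E_j^\pm$, $j\geq0$, is a mirror.
\end{lemma}

\begin{proof}
We have $|1+is|^2=1+s^2$, so the four mirrors $\pm\partial E$ and $\pm\partial E'$ are orthogonal to the unit circle. Therefore $z\mapsto3/\bar z$ sends each of them to its multiple by $3$. Using $\delta$, we see that all their multiples by powers of $3$ are mirrors.

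Fix $\s=\pm3^j$. For real $\rho\neq0$, let $S(\rho)$ be the circle through $\s$ with center $\s+i\rho$. We have just shown that $S(3^js)$ and $S(-3^js)$ are mirrors. In the coordinate $u=1/(z-\s)$, the circle $S(\rho)$ is the line $\im u=-1/(2\rho)$. The reflections in two lines $\im u=\pm h$ generate the reflections in all the lines $\im u=nh$ with $n$ odd. So $S(3^js/n)$ is a mirror for every odd integer $n$. Take $n=3^j$.
\end{proof}

Let $V<W$ be generated by the inversions in the circles $\partial E_j^\pm$. It preserves $C$. Let $Q$ be the set of points of $\hull(C)$ which lie in none of the open half-balls over the disks $E_j^\pm$, and let
\[
 J=C\setminus\bigcup_{j\geq0}\big(E_j^+\cup E_j^-\big)
\]
be its boundary at infinity. Then $VQ=\hull(C)$. Indeed, fix an interior point $o$ of $Q$. A point of a $V$-orbit in $\hull(C)$ which is nearest to $o$ lies in $Q$, since otherwise one of the generators would bring it nearer.

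\begin{lemma}\label{lem: cover}
We have $J\cap\L=\{is,\infty\}$. If $C$ meets a disk $B$ of the packing, then it crosses $\partial B$ at an angle of at least $\arccos s$.
\end{lemma}

\begin{proof}
The points of $J$ with positive real part are the points $x+is$ with $x\in(0,1-s]$ or $x\in[3^j+s,3^{j+1}-s]$ for some $j\geq0$. The disk $\omega\Delta/3$ has center $\frac13+is$ and radius $\frac13$, so it contains the first interval. The disk $3^j\Delta$ has center $2\cdot3^j$ and radius $3^j$. It contains the $j$-th of the remaining intervals, because
\[
 (3^j-s)^2+s^2<9^j .
\]
Symmetrically, the points of $J$ with negative real part are covered by $\omega^2\Delta/3$ and the disks $-3^j\Delta$. The point $is$ is the point of tangency of $\omega\Delta/3$ and $\omega^2\Delta/3$. This proves the first claim. The line $C$ is orthogonal to the boundaries of these two disks, and crosses $\pm3^j\partial\Delta$ at the angle $\arccos(s/3^j)$.

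Now let $z\in C\cap B$. The ray from $o$ to $z$, together with its endpoint, is compact in $\H^3\cup\Omega$, where $W$ acts properly discontinuously. So the ray meets only finitely many mirrors, and a terminal segment of it lies in a single translate $vQ$ with $v\in V$. Then $v^{-1}z\in J$, so $v^{-1}B$ is one of the disks listed above.
\end{proof}

We need a criterion for a sequence to go out a cusp.

\begin{lemma}\label{lem: cusp}
Let $\s\in\C$ be the point of tangency of two bounded disks of the packing whose centers lie on a horizontal line. Suppose that the points $q_n=(\s+x_n+iy_n,t_n)\in\hull(\L)$ converge to $\s$ and satisfy $y_n^2\leq x_n^2+t_n^2$. Then their images leave every compact subset of $M$.
\end{lemma}

\begin{proof}
Let $\rho$ be the smaller of the two radii. The point $q_n$ lies outside the half-balls over both disks, so
\[
 2\rho|x_n|\leq x_n^2+y_n^2+t_n^2\leq2(x_n^2+t_n^2).
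\]
Once $|x_n|\leq\rho/2$, this gives $|x_n|\leq t_n$. Hence
\[
 \frac{t_n}{x_n^2+y_n^2+t_n^2}\geq\frac1{4t_n}\longrightarrow\infty .
\]
The left side is the height of $q_n$ after $\s$ is sent to $\infty$ by $z\mapsto 1/(z-\s)$. Since $\s$ is parabolic, the injectivity radius of $M$ at the image of $q_n$ tends to $0$.
\end{proof}

\begin{proposition}\label{prop: closure}
The set of accumulation points of $\G C$ is exactly $\G C_0$.
\end{proposition}

\begin{proof}
Each of $C$ and $C_0$ is preserved by an inversion in $W$, so $WC=\G C$ and $WC_0=\G C_0$. The distinct circles $\delta^{-k}C$ converge to $C_0$, which gives one inclusion.

Conversely, suppose that $\g_n\in W$ and that the circles $\g_nC$ are distinct and converge to a circle $C'$. We first find a bounded sequence
\[
 p_n\in\hull(\g_nC)\cap\hull(\L).
\]
Start with any bounded sequence $p_n'\in\hull(\g_nC)$. If $p_n'\notin\hull(\L)$, then $p_n'$ lies in the half-space over a disk $B_n$ of the packing, at a bounded distance from $\hull(\partial B_n)$. By Lemma~\ref{lem: cover}, this plane crosses $\hull(\g_nC)$ at an angle of at least $\arccos s$. So $p_n'$ is at a bounded distance from the intersection of the two planes, which lies in $\hull(\L)$. This gives $p_n$.

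After multiplying $\g_n$ on the right by an element of $V$, we may assume that
\[
 q_n:=\g_n^{-1}p_n\in Q\cap\hull(\L).
\]
The images of the $q_n$ stay in a compact subset of $M$. The $\g_n$ are distinct, so no subsequence of $(q_n)$ is bounded in $\H^3$. Passing to a subsequence, $q_n$ converges to a point of $J\cap\L=\{is,\infty\}$. Lemma~\ref{lem: cusp}, with $y_n=0$, excludes the point $is$. So $q_n\to\infty$.

Choose $k_n\to\infty$ so that $q_n'=\delta^{-k_n}q_n$ has Euclidean norm in $[1,9]$, and pass to a subsequence along which $q_n'$ converges to a point $q'$ of the closed upper half space. The first coordinate of $q_n'$ has imaginary part $y_n=9^{-k_n}s\to0$.

Suppose $q'\notin\H^3$. By~\eqref{eq: crown}, $q'$ is a point $\s=\pm3^l$ with $l\in\{0,1,2\}$. Write $q_n'=(\s+x_n+iy_n,t_n)$. Since $q_n\in Q$, the point $q_n'$ lies outside the half-ball over $\delta^{-k_n}E^\pm_{2k_n+l}$. This disk has center $\s+iy_n$ and radius $y_n$, so $x_n^2+t_n^2\geq y_n^2$. Lemma~\ref{lem: cusp} now gives a contradiction, because $q_n$ and $q_n'$ have the same image in $M$.

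Hence $q'\in\H^3$. The elements $\g_n\delta^{k_n}\in W$ carry the bounded sequence $q_n'$ to the bounded sequence $p_n$. Along a subsequence they are therefore equal to a fixed $\g\in W$, and
\[
 C'=\lim_n\g\,\delta^{-k_n}C=\g C_0 . \qedhere
\]
\end{proof}

\subsection{Varying the Group}

We use a gluing operation of the kind introduced for polyhedral packings in~\cite{KN}. Let $\mc F$ and $\mc F'$ be admissible, and let $O\in\mc F$ and $O'\in\mc F'$ be the two sides of one circle. Suppose that the two families have the same points of tangency on this circle. Then
\[
 (\mc F\setminus\{O\})\cup(\mc F'\setminus\{O'\})
\]
is admissible, and its circumscribed disks are those of $\mc F$ together with those of $\mc F'$. Indeed, an arc of $\partial O$ between consecutive points of tangency is a side of one interstice of each family. There is only one round disk in which this arc is a complete geodesic. So the two interstices have the same circumscribed disk, and they merge into one ideal polygon. The other interstices do not change.

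\begin{lemma}\label{lem: many}
The groups $\G(\mc F)$, with $\mc F$ admissible and satisfying $(\ast)$, fall into infinitely many commensurability classes.
\end{lemma}

\begin{proof}
For $n\geq4$, let $\mc R_n$ consist of a symmetric ring of $n$ congruent disks, each tangent to the next, and the exterior of the circle which encloses and touches all of them. Its interstices are a regular $n$-gon and $n$ triangles, so it is admissible. The exterior disk has $n$ equally spaced points of tangency, and each disk of the ring has three.

We perform three gluings. First glue $\mc F_0$ to its mirror image along $\partial(\omega E)$. The mirror image of $O_-$ then has six points of tangency, which are M\"obius equivalent to the vertices of a regular hexagon. Along this disk, glue in a M\"obius copy of $\mc R_6$, using its exterior disk. Each of the six new disks has three points of tangency. Along one of them, glue in a M\"obius copy of $\mc R_n$, using a disk of its ring. This is possible because all disks with three marked boundary points are equivalent. The resulting family $\mc F_n$ satisfies $(\ast)$.

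Let $k_n$ be the field generated by the inversive distances between all pairs of disks of the packing of $\G(\mc F_n)$. It depends only on the limit set up to M\"obius maps, so it is a commensurability invariant. Represent disks by unit vectors in $\R^{3,1}$. Then $k_n$ lies in the field generated by the coordinates of the finitely many members and circumscribed disks of $\mc F_n$. Hence the algebraic numbers in $k_n$ have bounded degree.

On the other hand, the disks circumscribed about the triangles of $\mc R_n$ again form a symmetric ring of $n$ tangent disks. The inversive distance between two second neighbors in this ring is
\[
 \frac{2\sin^2(2\pi/n)}{\sin^2(\pi/n)}-1=3+4\cos(2\pi/n).
\]
So $\cos(2\pi/n)\in k_n$. The degree of this number tends to infinity with $n$. Thus each commensurability class contains $\G(\mc F_n)$ for only finitely many $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: example}}

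Let $\mc F$ satisfy $(\ast)$. The set $C\cap\L$ contains the limit set of the non-elementary group $V$, so it is uncountable. By~\eqref{eq: crown}, $C_0\notin\G C$. Proposition~\ref{prop: closure} gives $\overline{\G C}=\G C\cup\G C_0$. The union of the planes over a closed set of circles is closed in $\H^3$, so $\overline P=P\cup P_0$. This set has measure zero, and hence $P\cap M^*$ is not dense in $M^*$.

The preimage of $P$ in $\H^3$ meets $\hull(C_0)$ in countably many geodesics. The preimage of $M^*$ meets $\hull(C_0)$ in a non-empty open set. So some point of $P_0\cap M^*$ is not in $P$, and $P\cap M^*$ is not closed in $M^*$. The last assertion of the theorem follows from Lemma~\ref{lem: many}. \qed

\begin{remark}\label{rem: thick}
We compare the example with two statements in~\cite{Khalil}, in the notation of that paper. Let $x$ be a frame tangent to $\hull(C)$ such that $x^-=\infty$ and $x^+$ is an endpoint of the arc $C\cap\Delta$. The point $x^+$ is fixed by a hyperbolic element of $\G^C$, namely the product of the inversions in $\partial E_0^+$ and $\partial E_1^+$. Also, $C\cap\L$ meets every $E_j^+$. So the set of return times $R(x)$, which is an affine copy of $C\cap\L\cap\C$, is $K$-thick for some $K$. Finally, $\infty$ is not on the boundary of a disk of the packing, since every half-plane meets one of the disks $\pm9^k\Delta$. Thus, without its hypothesis of rank-$1$ unboundedness, \cite[Theorem 1.2]{Khalil} would fail even with the weaker conclusion ``closed or dense''.

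The example also shows that~\cite[Corollary 1]{Khalil}, according to which a non-closed orbit has uncountable closure, does not hold as stated. The argument given there requires the orbit to be non-discrete. This does not affect Theorem~\ref{thm: Khalil}.
\end{remark}

\section{Blow-ups of Compact Subsets of the Line}\label{section: blowups}

This section contains the main new ingredient of Theorem~\ref{thm: trichotomy}. It does not involve the group $\G$.

\begin{proposition}\label{prop: blowup}
Let $\mc K$ be a non-empty $\mathrm{PSL}_2(\R)$-invariant family of compact subsets of $\Rh$, each having at least three points. Assume that every Hausdorff limit of members of $\mc K$ which has at least three points belongs to $\mc K$. Then some member of $\mc K$ either contains a uniformly perfect Cantor set or has at most two non-isolated points.
\end{proposition}

We argue by contradiction. For the rest of the section, assume that every member of $\mc K$ has at least three non-isolated points and contains no uniformly perfect Cantor set. In particular, no member contains an interval. Fix $K\in\mc K$ with $\infty\notin K$.

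\subsection{The Tree of Gaps}

A \textbf{gap} of a compact subset of $\Rh$ is a bounded component of its complement in $\R$. List the gaps of $K$ in order of non-increasing length. For a gap $g$, remove all earlier gaps from $[\min K,\max K]$, and let $I(g)$ be the component of the remainder which contains $g$. Then $g$ is a longest gap in $I(g)$, and it cuts $I(g)$ into two closed intervals. Each of these is either a point, or is equal to $I(g')$, where $g'$ is the first gap that it contains. In the latter case we call $g'$ a \textbf{child} of $g$.

This makes the set of gaps a rooted tree $T$ of degree at most $3$. The descendants of $g$ are the other gaps in $I(g)$. There is a constant $c$ such that
\begin{equation}\label{eq: porous}
 |I(g)|\leq c|g|\qquad\text{for every gap } g.
\end{equation}
Otherwise, rescaling suitable intervals $I(g)$ to $[0,1]$ and passing to a limit would give a member of $\mc K$ which contains $[0,1]$.

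Let $u$ be the top vertex of the path in $T$ between two gaps $g$ and $g'$. Then $u$ is a longest gap in the convex hull of $g\cup g'$, and every vertex $w$ of the path satisfies
\begin{equation}\label{eq: path}
 w\subset I(u),\qquad \min(|g|,|g'|)\leq|w|\leq|u|\leq\diam(g\cup g').
\end{equation}

For $N\geq1$, let $T_N$ be the forest obtained from $T$ by deleting the edge between $g$ and its child $g'$ whenever $|g|>N|g'|$. The \textbf{branches} at a vertex of a forest are the pieces into which the removal of that vertex cuts its component. An \textbf{$R$-fork} is a vertex with three branches, each having at least $R$ vertices. Put $R_r=12\cdot4^r$.

\begin{lemma}\label{lem: forks}
There are $N$ and $m$ with the following property. For every vertex $v$ there is an integer $0\leq r\leq m$ such that $v$ is within distance $r$, in $T_N$, of an $R_r$-fork of $T_N$.
\end{lemma}

\begin{proof}
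Otherwise, for each $n$ there is a vertex $v_n$ for which the statement fails with $N=m=n$. Let $K_n$ be the image of $K$ under the increasing affine map which sends $v_n$ to $(0,1)$. We regard $T$ also as the tree of gaps of $K_n$. Passing to a subsequence, $K_n$ converges to a set $K_\infty$, and either $v_n$ is constant or $|v_n|\to0$. In the second case $K_\infty$ contains $0$, $1$ and $\infty$. So $K_\infty\in\mc K$ in both cases.

Every gap $g$ of $K_\infty$ is the limit of gaps $g^n$ of $K_n$, which are uniquely determined for large $n$. Fix two gaps $g$ and $h$ of $K_\infty$. By~\eqref{eq: porous} and~\eqref{eq: path}, the vertices of the path from $g^n$ to $h^n$ lie in a bounded interval, and their lengths are bounded below. As they are disjoint, their number is bounded. By a diagonal argument we may assume that, for each pair $g,h$, this path is of the form $w_0^n,\dots,w_l^n$ for all large $n$, with fixed gaps $w_i$ of $K_\infty$ and fixed parent--child relations.

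These paths make the set of gaps of $K_\infty$ into a tree $T_\infty$. Each finite subtree of $T_\infty$ embeds in the forest $T_n$ by $g\mapsto g^n$ for all large $n$, since the ratios of lengths along its edges stay bounded.

We claim that $T_\infty$ has a vertex with three infinite branches. Choose non-isolated points $x_1<x_2<x_3\leq\infty$ of $K_\infty$. Since $K_\infty$ contains no interval, for each $i$ there are distinct gaps $g_{i,k}$ which converge to $x_i$ as $k\to\infty$. The top vertex of the path from $g_{1,k}$ to $g_{2,k}$ stays in a bounded set, and for large $k$ it is at least as long as some fixed gap between $x_1$ and $x_2$. Along a subsequence it is therefore a fixed gap $u\subset[x_1,x_2]$, and both branches below $u$ are infinite.

If $x_3=\infty$, then~\eqref{eq: porous} shows that $g_{3,k}$ is not a descendant of $u$ for large $k$. So the branch above $u$ is infinite too. If $x_3<\infty$, we find in the same way a gap $u'\subset[x_2,x_3]$ with two infinite branches below it. Exchanging $u$ and $u'$ if necessary, we may assume that $u'$ is not a descendant of $u$. The branch above $u$ then contains one of the infinite branches below $u'$. This proves the claim.

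Let $r$ be the distance in $T_\infty$ from the gap $(0,1)$ to such a vertex. That vertex is an $R_r$-fork of some finite subtree containing $(0,1)$. Hence, for large $n$, the vertex $v_n$ is within distance $r\leq n$ of an $R_r$-fork in $T_n$. This contradicts the choice of $v_n$.
\end{proof}

\subsection{Counting Forks}

Fix $N$ and $m$ as in Lemma~\ref{lem: forks}, and put $\ell=12\cdot2^m$. The next proof adapts the count of trifurcations due to Burton and Keane~\cite{BK}.

\begin{lemma}\label{lem: count}
Every component of $T_N$ is infinite. If a finite subtree $F$ of $T_N$ is joined to the rest of $T_N$ by at most two edges, then $|F|\leq\ell$.
\end{lemma}

\begin{proof}
Let $F$ be a finite subtree joined to the rest of $T_N$ by $e\leq2$ edges. Suppose that $F$ contains exactly $f\geq1$ of the $R$-forks of $T_N$, and let $S$ be the subtree which they span. We have $\sum_{v\in S}(2-\deg_Sv)=2$, and the vertices of $S$ which are not $R$-forks have degree at least $2$ in $S$. Summing over the $f$ forks only, we get
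\[
 \sum(3-\deg_Sv)\geq f+2 .
\]
So at least $f+2$ branches at these forks are disjoint from $S$. These branches are pairwise disjoint, and at most two of them are not contained in $F$. Each has at least $R$ vertices. Hence $f\leq|F|/R$.

A ball of radius $r$ in $T_N$ has at most $3\cdot2^r$ vertices. So at most $3e\cdot2^m$ vertices of $F$ are within distance $m$ of $T_N\setminus F$. By Lemma~\ref{lem: forks}, every other vertex of $F$ is within distance $r$ of an $R_r$-fork lying in $F$, for some $r\leq m$. Therefore
\[
 |F|\leq3e\cdot2^m+\sum_{r=0}^m3\cdot2^r\,\frac{|F|}{R_r}\leq3e\cdot2^m+\frac{|F|}2 .
\]
This is impossible if $e=0$, and it gives $|F|\leq\ell$ in general.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: blowup}}

We work in the component of the root in $T_N$. Call a vertex of this component \emph{live} if it has infinitely many descendants in it. The root is live by Lemma~\ref{lem: count}, and every live vertex has a live child.

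Consider a finite descending path of live vertices, each of which has exactly one live child. Add to it the non-live children of its vertices, and their descendants in the component. The result is a finite subtree, joined to the rest of $T_N$ by at most two edges. So the path has at most $\ell$ vertices. Thus, among any $\ell+1$ consecutive vertices of a descending live path, one has two live children.

Let $A_k$ be the union of the disjoint intervals $I(g)$, over the live vertices $g$ of depth $k$, and let $A=\bigcap_kA_k$. This is a non-empty compact subset of $K$. A point $x\in A$ determines an infinite descending path of live vertices. If a vertex $g$ of this path has two live children, then $A\cap I(g)$ contains a point $y$ on the other side of $g$ from $x$, and
\[
 |g|\leq|x-y|\leq c|g| .
\]
The lengths of these vertices $g$ tend to $0$. The first is at least $N^{-\ell}$ times the length of the root, and each later one is at least $N^{-\ell-1}$ times the previous one. So $A$ is uniformly perfect. It contains no interval, so it is a Cantor set. This contradicts our assumption on $K$. \qed

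\section{Accumulation on Elementary Planes}\label{section: trichotomy}

We now prove Theorem~\ref{thm: trichotomy}. Throughout this section, $\G$ is a packing group, and $\mc S\subset\mc C^*$ is a $\G$-invariant set whose closure $X$ is not all of $\mc C_\L$.

\subsection{Isolation}

The first lemma is an application of the isolation method of~\cite{MMO1}; compare~\cite[\S 5]{Khalil} and~\cite[\S 3]{BO}.

\begin{lemma}\label{lem: angles}
The following hold.
\begin{enumerate}
\item There is $\theta>0$ such that every circle of $X$ which meets a disk $B$ of the packing crosses $\partial B$ at an angle of at least $\theta$.
\item $X\subset\mc C^*$.
\item An accumulation point of $\mc S$ whose orbit is closed is elementary.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that $\partial B\notin X$ for every disk $B$ of the packing. Indeed, let $B'$ be the other side of $\partial B$. It meets $\L$, its stabilizer is a lattice in its isometry group, and every separating circle meets it. So Theorem~\ref{thm: BO}(a) would apply to any sequence in $\mc S$ converging to $\partial B$.

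Suppose that circles $C_n\in\mc S$ cross the boundaries of disks $B_n$ at angles tending to $0$. By (P1) and (P2), after translating and passing to a subsequence, we may assume that $B_n=B$ and that the geodesics $\hull(C_n)\cap\hull(\partial B)$ converge to a geodesic. Then $C_n\to\partial B$, which we have excluded. This proves (1) for circles in $\mc S$. Meeting $B$ is an open condition, so (1) holds for $X$.

Let $D\in X$. If $D$ meets $\Omega$, it crosses a circle contained in $\L$, so it is separating. If $D\subset\L$ and one side of $D$ misses $\L$, then that side is a disk of the packing, which we have excluded. This proves (2).

Finally, suppose that $C_n\in\mc S$, $C_n\neq D$ and $C_n\to D$, where $\G D$ is closed and $D$ is not elementary. By Theorem~\ref{thm: Khalil}, $\G^D$ is finitely generated and non-elementary. Choose three points of its limit set. Along a subsequence, the circles $C_n$ miss one of them, say $\xi$. Let $\eta$ be another, and let $F$ be the circle through $\xi$ and $\eta$ which is orthogonal to $D$. For large $n$, the circle $C_n$ crosses $F$ at a point near $\xi$ and different from $\xi$. So $C_n$ meets the geodesic from $\xi$ to $\eta$ in one of the two sides of $D$. Both sides meet $\L$, by (2). Theorem~\ref{thm: BO}(a) gives $X=\mc C_\L$, a contradiction.
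\end{proof}

\subsection{Slices of the Limit Set}

\begin{lemma}\label{lem: slices}
Let $Y\subset X$ be non-empty, closed and $\G$-invariant. Assume that no circle in $Y$ is preserved by a parabolic element of $\G$. Then the family
\[
 \mc K=\{\Rh\cap g^{-1}\L:\ g\in G,\ g\Rh\in Y\}
\]
satisfies the hypotheses of Proposition~\ref{prop: blowup}.
\end{lemma}

\begin{proof}
The family is invariant, and its members have at least three points by Lemmas~\ref{lem: separating} and~\ref{lem: angles}. Suppose that $D_n=g_n\Rh\in Y$, and that $K_n=\Rh\cap g_n^{-1}\L$ converges to a set $K$ which contains three distinct points $a_1,a_2,a_3$. After multiplying $g_n$ on the right by elements of $\mathrm{PSL}_2(\R)$ which tend to the identity, we may assume that these three points lie in every $K_n$. Fix a point $o$ on the geodesic from $a_1$ to $a_2$. Then $g_no\in\hull(\L)$. We are free to multiply $g_n$ on the left by elements of $\G$.

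\subsubsection*{\textbf{Claim}} The images of the points $g_no$ stay in a compact subset of $M$.

Otherwise, by (P2), we may assume that $\infty$ is a parabolic fixed point and that $g_no=(z_n,t_n)$ with $t_n\to\infty$. Each $D_n$ is then a line, or a circle of Euclidean radius at least $t_n$.

Suppose $\infty$ has rank $2$. Translating by its stabilizer, we may assume that the $D_n$ meet a fixed bounded set, so they accumulate on a line in $Y$. This line is preserved by no parabolic element, so its translates are dense among the lines parallel to it. All these lines then belong to $Y$. Some of them cross a bounded disk of the packing at arbitrarily small angles, contrary to Lemma~\ref{lem: angles}.

Suppose $\infty$ has rank $1$. We may assume that the half-planes $\{\im z>1\}$ and $\{\im z<-1\}$ are disks of the packing, so that $|\im z_n|\leq1$. Let $\varphi_n(z)=(z-\re z_n)/t_n$. Then $\varphi_ng_no\to(0,1)$, so along a subsequence $\varphi_ng_n$ converges to some $h\in G$. Since
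\[
 \varphi_n\L\subset\{|\im z|\leq1/t_n\}\cup\{\infty\},
\]
the three points $ha_i$ lie on $\Rh$. Hence $\varphi_nD_n\to h\Rh=\Rh$. The images under $\varphi_n$ of the lines $\im z=\pm1$ also converge to $\Rh$. So for large $n$, the circle $D_n$ cannot cross either line at an angle of at least $\theta$. By Lemma~\ref{lem: angles}, it misses both half-planes. As $t_n>1$, it must be a horizontal line, and it is then preserved by the stabilizer of $\infty$. This contradiction proves the claim.

\medskip

We may therefore assume that $g_n\to g\in G$. Then $D=g\Rh\in Y$, and $K\subset\Rh\cap g^{-1}\L$ because $\L$ is closed. Conversely, let $x\in\Rh\setminus K$. Some open arc $I$ around $x$ misses $K_n$ for all large $n$, so $g_nI$ lies in a disk of the packing. The diameters of these arcs are bounded below. By (P1), we may assume that they lie in a single disk $B$. Thus $gI\subset\overline B$. Since $D$ is separating, it is not equal to $\partial B$, so it meets $B$ and crosses $\partial B$ transversally. Hence the open arc $gI$ lies in $B$, and $gx\notin\L$. So $K=\Rh\cap g^{-1}\L\in\mc K$.
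\end{proof}

\subsection{Proof of Theorem~\ref{thm: trichotomy}}

Assume that $\mc S$ is not dense in $\mc C_\L$, and let $X'$ be its set of accumulation points. This set is closed and $\G$-invariant. Recall from Lemma~\ref{lem: separating} that a fixed compact subset of $\mc C$ meets every orbit in $\mc C^*$. If $X'$ is empty, then $\mc S$ has only finitely many points in this compact set, and every subset of $\mc S$ is closed. So (1) holds.

Suppose $X'$ is not empty. By the same compactness and Zorn's lemma, it contains a minimal non-empty closed invariant subset $Y$. Assume, for a contradiction, that $Y$ contains no elementary circle.

Then no orbit in $Y$ is discrete. Indeed, a discrete orbit is open in its closure, so by minimality it would be equal to $Y$. It would thus be closed, and hence elementary by Lemma~\ref{lem: angles}(3). Also, no orbit in $Y$ is dense in $\mc C_\L$. By parts (b) and (c) of Theorem~\ref{thm: BO}, no circle $D\in Y$ is preserved by a parabolic element, and no set $D\cap\L$ with $D\in Y$ contains a uniformly perfect Cantor set.

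Lemma~\ref{lem: slices} and Proposition~\ref{prop: blowup} now give a circle $D\in Y$ such that $D\cap\L$ has at most two non-isolated points. This circle is elementary, a contradiction. So (3) holds. \qed

\section{Orbit Closures for Integral Packings}\label{section: integral}

In this last section we prove Theorem~\ref{thm: integral}. Let $\G$ be a packing group which preserves a lattice $L\subset\R^{3,1}$ on which the form $\langle\cdot,\cdot\rangle$ takes integer values. Points of $\partial\H^3$ correspond to null lines and circles to positive lines, and incidence corresponds to orthogonality. A subspace, a point or a circle is \textbf{rational} if it is spanned by vectors of $L$.

\begin{lemma}\label{lem: rational}
Parabolic fixed points are rational. A circle $C$ is rational if $\G^C$ is non-elementary, or if $C\in\mc C^*$ and $C\cap\L$ has only finitely many non-isolated points. A separating circle has a closed orbit if and only if it is rational.
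\end{lemma}

\begin{proof}
The fixed point of a parabolic element $\g$ is the image of $(\g-1)^2$, so it is rational. A non-elementary Fuchsian group fixes no non-zero vector of $\R^{2,1}$. So if $\G^C$ is non-elementary, the line of $C$ is the space of vectors fixed by the side-preserving subgroup of $\G^C$, and it is rational. In the second case $C\cap\L$ has at least three isolated points. They are parabolic by Lemma~\ref{lem: separating}, so $C$ is again rational.

Together with Theorem~\ref{thm: Khalil}, this shows that a separating circle with a closed orbit is rational. Conversely, the orbit of a positive vector of $L$ is a closed discrete subset of a level set of the form, so rational circles have closed orbits.
\end{proof}

\begin{lemma}\label{lem: irrational}
Let $C\in\mc C^*$ be irrational, and suppose that $\G C$ is not dense in $\mc C_\L$. Then $\G C$ has an irrational accumulation point.
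\end{lemma}

\begin{proof}
Suppose that all accumulation points are rational, and let $v$ be a unit vector representing $C$. Let $B$ be a disk of the packing which meets $C$. By (P1) and Lemma~\ref{lem: rational}, $\partial B$ is represented by a vector $b\in L$. Let $l_B=\hull(C)\cap\hull(\partial B)$, and let $\Pi_B\subset v^\perp$ be the $2$-dimensional subspace spanned by the endpoints of this geodesic. Distinct disks give distinct subspaces. Since $v^\perp$ is irrational, $\Pi_B$ is rational for at most one $B$.

Assume that $\Pi_B$ is irrational. We claim that $\langle v,b\rangle^2\in\Q$. One endpoint of $l_B$ is not parabolic, so there are distinct elements $\g_n\in\G^B$ such that the geodesics $\g_nl_B$ meet a fixed compact set. The circles $\g_nC$ are distinct. Otherwise $l_B$ would be the axis of a hyperbolic element $\g\in\G^B$, and $\Pi_B$ would be the image of $\g-1$, which is rational. So a subsequence of $\g_nC$ converges to a rational circle, represented by some $w\in L$. Since $\g_nb=b$, we get
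\[
 \langle v,b\rangle^2=\lim_n\langle\g_nv,b\rangle^2=\frac{\langle w,b\rangle^2}{\langle w,w\rangle}\in\Q .
\]

It follows that $b$ lies in one of the $\Q$-subspaces
\[
 L_d=\{u\in L\otimes\Q:\ \langle v,u\rangle\in\sqrt d\,\Q\},\qquad d\geq1\text{ squarefree}.
\]
Each $L_d$ is a proper subspace, because $C$ is irrational. The numbers $\sqrt d$ are linearly independent over $\Q$, while $\langle v,L\otimes\Q\rangle$ has dimension at most $4$. So only finitely many $d$ are needed. Allowing for the one exceptional disk, we conclude that the vectors of all disks of the packing which meet $C$ lie in a finite union $\mc H$ of rational hyperplanes of $\R^{3,1}$.

The set $C\cap\L$ contains no arc, by Theorem~\ref{thm: BO}(c) and Lemma~\ref{lem: rational}. So each of its non-isolated points is a limit of distinct disks which meet $C$. The diameters of these disks tend to $0$, so their lines converge to the null line of that point. This null line therefore lies in $\mc H\cap v^\perp$. A rational hyperplane meets $v^\perp$ in a $2$-dimensional subspace, which contains at most two null lines. Thus $C\cap\L$ has only finitely many non-isolated points. By Lemma~\ref{lem: rational}, $C$ is rational, a contradiction.
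\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: integral}]
Let $X=\overline{\G C}$. By hypothesis and Lemma~\ref{lem: rational}, the set $X\cap\mc C^*$ consists of rational circles and finitely many irrational orbits, so it is countable. In particular $X\neq\mc C_\L$, and Lemma~\ref{lem: angles} gives $X\subset\mc C^*$.

Suppose $\G C$ is not closed, so that $C$ is irrational. By Lemma~\ref{lem: irrational}, each irrational orbit in $X$ accumulates on an irrational orbit in $X$. This relation is transitive, and there are only finitely many such orbits. So one of them accumulates on itself. Its closure is then a non-empty perfect subset of $X$, which is impossible since $X$ is countable.
\end{proof}

\begin{thebibliography}{MMO22}

\bibitem[Ahl64]{Ahlfors}
L.~V. Ahlfors, \emph{Finitely generated Kleinian groups}, Amer. J. Math. \textbf{86} (1964), 413--429.

\bibitem[BO22]{BO}
Y.~Benoist and H.~Oh, \emph{Geodesic planes in geometrically finite acylindrical $3$-manifolds}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 514--553; arXiv:1802.04423.

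\bibitem[Bow93]{Bowditch}
B.~H. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113} (1993), 245--317.

\bibitem[BK89]{BK}
R.~M. Burton and M.~Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. \textbf{121} (1989), 501--505.

\bibitem[Kha17]{Khalil}
O.~Khalil, \emph{Geodesic planes in geometrically finite manifolds}, arXiv:1712.00687.

\bibitem[KN19]{KN}
A.~Kontorovich and K.~Nakamura, \emph{Geometry and arithmetic of crystallographic sphere packings}, Proc. Natl. Acad. Sci. USA \textbf{116} (2019), 436--441.

\bibitem[LLM20]{LLM}
R.~Lodge, Y.~Luo and S.~Mukherjee, \emph{Circle packings, kissing reflection groups and critically fixed anti-rational maps}, arXiv:2007.03558.

\bibitem[MMO17]{MMO1}
C.~T. McMullen, A.~Mohammadi and H.~Oh, \emph{Geodesic planes in hyperbolic $3$-manifolds}, Invent. Math. \textbf{209} (2017), 425--461.

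\bibitem[MMO22]{MMO2}
C.~T. McMullen, A.~Mohammadi and H.~Oh, \emph{Geodesic planes in the convex core of an acylindrical $3$-manifold}, Duke Math. J. \textbf{171} (2022), 1029--1060.

\bibitem[Mil26]{Miller}
N.~Miller, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds}, arXiv:2610.23594.

\bibitem[Oh25]{Oh}
H.~Oh, \emph{Dynamics and rigidity through the lens of circles}, Proceedings of the ICM 2026; arXiv:2510.10771.

\bibitem[Rat91]{Ratner}
M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem[Sha91]{Shah}
N.~A. Shah, \emph{Closures of totally geodesic immersions in manifolds of constant negative curvature}, Group Theory from a Geometrical Viewpoint (Trieste, 1990), World Scientific, 1991, 718--732.

\bibitem[Zha21a]{ZhangExotic}
Y.~Zhang, \emph{Existence of an exotic plane in an acylindrical $3$-manifold}, arXiv:2101.08956.

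\bibitem[Zha21b]{Zhang}
Y.~Zhang, \emph{Elementary planes in the Apollonian orbifold}, arXiv:2111.10277.

\end{thebibliography}

\end{document}
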